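# Witness Sets for Minimum-Degree k-Trees and Telephone k-Multicast

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many networks need to reach only $k$ of their $t$ terminals, and the designer may choose which ones. We study this choice in undirected graphs whose nodes have limited fan-out. We show that a tree containing $k$ terminals, with maximum degree at most one above the optimum, can be found in polynomial time. This is best possible unless P = NP, and it settles the approximability of the minimum-degree Steiner $k$-tree problem. We then give an $O(\log k/\log\log k)$-approximation for telephone $k$-multicast and for the minimum-poise Steiner $k$-tree problem, improving on the ratio $\tilde O(t^{1/3})$. Both algorithms are deterministic. They combine *witness set* lower bounds with contraction. Van Dyk, Klause, Koenemann and Megow used similar witness sets for parcel sortation.

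## 1 Introduction

Suppose that a database is to be replicated at any $k$ of $t$ eligible sites, and that updates reach these sites along a tree. A node with many children in the tree is a bottleneck, so we want the degrees to be small. If each node can serve only one neighbour at a time, then we also want the tree to be shallow.

Good algorithms for both goals have long been known when $k=t$. They rely on a counting argument: if many disjoint regions can be entered only from a small node set $W$, then some node of $W$ has large degree. When $k<t$, we know neither which regions an optimal tree enters nor which nodes of $W$ it contains. This paper shows how to use the counting argument in spite of this.

**The problems.** Let $G=(N,E)$ be an undirected graph with $n$ nodes, let $R\subseteq N$ be a set of $t$ terminals, and let $k\le t$.

- **Min-degree $k$-tree:** find a subtree of $G$ that contains at least $k$ terminals and has the smallest maximum degree. We denote the optimum by $\Delta^*$.

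- **Telephone $k$-multicast:** a root $r$ holds a message. In each round, every informed node may call one neighbour, which then becomes informed. Find a schedule that informs at least $k$ terminals in the fewest rounds. We denote the optimum by $\tau^*$.

- **Min-poise $k$-tree:** the *poise* of a rooted tree is its height plus the largest number of children of a node. Find a tree rooted at $r$ that contains at least $k$ terminals and has the smallest poise.

We assume that $G$ is connected, since components can be treated separately. We also assume that $k\ge3$, since shortest paths handle smaller values. Logarithms are in base 2. For a function $w$ on nodes, we write $w(X)=\sum_{v\in X}w(v)$.

### 1.1 Our results

Our first result determines how well the min-degree $k$-tree problem can be approximated. The earlier polynomial-time guarantees that we know of lose a factor or an additive term polynomial in $k$ or $t$ [7, 10].

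**Theorem 1.** *There is a polynomial-time algorithm that finds a tree with at least $k$ terminals and maximum degree at most $\Delta^*+1$.*

We prove a more general statement, with node weights and individual degree bounds.

**Theorem 2.** *Let $r\in N$, $w:N\to\mathbb Z_{\ge0}$ and $b:N\to\mathbb Z_{\ge1}$. Let $\mathrm{OPT}$ be the largest weight of a tree that contains $r$ and in which every node $v$ has degree at most $b(v)$. In polynomial time, using $n$ minimum-cost circulation computations, one can find a tree of weight at least $\mathrm{OPT}$ that contains $r$ and in which every node $v$ has degree at most $b(v)+1$.*

For example, one can efficiently find a tree of maximum degree at most three that has at least as many nodes as a longest path.

Our use of witness sets parallels the work of Van Dyk, Klause, Koenemann and Megow [18]. They minimize out-degrees inside the transitive closure of an out-tree. In that setting they show that witness sets are exact for a single source, and they handle several sources by contracting the tree from the leaves upwards.

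A depth-first search places *any* connected graph inside the transitive closure of an out-tree. We show that keeping only the cuts of this tree costs one unit of degree. A bottom-up contraction then solves the resulting problem exactly, including the choice of terminals.

A depth-first search gives no control over height. For the other two problems we use witness sets made of disjoint balls, weighted by the solution of a linear program.

**Theorem 3.** *Telephone $k$-multicast and min-poise $k$-tree have deterministic polynomial-time $O(\log k/\log\log k)$-approximation algorithms. The multicast schedule has at most $12\,\tau^*\lceil \log k/\log\tau^*\rceil$ rounds.*

This improves the ratio $\tilde O(t^{1/3})$ of Hathcock, Kortsarz and Ravi [7] for both problems. It matches the ratio that Elkin and Kortsarz [4] obtained for multicast in the special case $k=t$.

### 1.2 Related work

For $k=t$, Theorem 1 is due to Fürer and Raghavachari [5]. Their witness sets go back to Chvátal [2] and Win [19]. Singh and Lau [16] obtained the same degree guarantee for spanning trees with edge costs, by iterative relaxation. That method does not appear to extend to $k$-trees [11, 12].

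For general $k$, Khandekar, Kortsarz and Nutov [10] gave an $\tilde O(\sqrt k)$-approximation for min-degree $k$-tree, which also works in digraphs. Kortsarz and Nutov [11] reduced the problem to min-degree group Steiner tree at the cost of a factor $O(\log k)$. With the algorithm of Guo et al. [6], this gives the ratio $O(\log^3 n)$ in quasi-polynomial time. The group problem contains set cover, so this route cannot give a constant ratio unless P = NP. For graphs of bounded treewidth, [11] also uses a tree of separators in which all edges join ancestors to descendants.

Ravi [13] introduced poise as a tool for telephone broadcast. For $k=t$, Bar-Noy, Guha, Naor and Schieber [1] obtained the multicast ratio $O(\log t)$, and Elkin and Kortsarz [4] improved it to $O(\log t/\log\log t)$. For general $k$, Hathcock, Kortsarz and Ravi [7] gave the ratio quoted above, as well as schedules of length $\tilde O(\tau^*+\sqrt k)$ in digraphs. See [9] for recent work on directed multicast.

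Section 5 borrows from [3, 4, 7] the ideas of greedily packing small trees and of attaching the remaining terminals to them under degree bounds. Linear programs with length-bounded flows were used for poise in [8], and degree constraints scaled by the presence of a node appear in [11]. Our contribution there is a contraction that discards terminals without losing any LP value.

## 2 Hardness

The following standard observation shows that Theorem 1 cannot be improved.

**Proposition 4.** *It is NP-hard to decide whether $\Delta^*\le2$.*

**Proof.** Take $R=N$ and $k=n$. Then $\Delta^*\le2$ if and only if $G$ has a Hamiltonian path. ∎

Telephone multicast is NP-hard to approximate within $3-\epsilon$, even when all nodes must be informed [3]. We do not claim that the ratio in Theorem 3 is optimal.

## 3 Combinatorial lower bounds

Fix a root $r$, and direct all trees away from it. Consider a class of trees in which each node $u$ has at most $\beta(u)$ children. A *witness set* for this class consists of a node set $W$, pairwise disjoint node sets $X_1,\dots,X_\ell$, and nodes $q_i\in X_i$. We require that every tree in the class that contains $q_i$ has an arc from $W$ to $X_i$. These arcs are distinct, so every tree $H$ in the class satisfies

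$$|\{i: q_i\in V(H)\}|\le \beta(W\cap V(H)). \tag{1}$$

If all $q_i$ must be reached by a tree of maximum degree $\Delta$, then (1) gives $\Delta\ge\lceil(\ell+|W|-1)/|W|\rceil$. This has the same form as the single-source bound of [18]. In our problems both sides of (1) depend on the unknown tree, and we deal with this in two ways.

### 3.1 The cuts of a depth-first search tree

Let $D$ be a depth-first search tree of $G$ rooted at $r$. For a node $c$, let $N_c$ be the set consisting of $c$ and its descendants. For $c\ne r$, let $p(c)$ be its parent.

Every edge of $G$ joins a node to one of its descendants [17]. Direct each edge towards the descendant, and call the resulting arc set $A$. Thus $A$ is contained in the transitive closure of $D$. Any family of disjoint sets $N_c$ with $c\ne r$ yields a witness set, in which $W$ consists of the tails of the arcs entering these sets.

Given degree bounds $b$, put $\beta(r)=b(r)$, and put $\beta(v)=b(v)-1$ for $v\ne r$.

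**Definition 5.** An arc $uv\in A$ *covers* a node $c$ if $v\in N_c$ and $u\notin N_c$. A set $F\subseteq A$ is *admissible* if each node $u$ is the tail of at most $\beta(u)$ arcs of $F$. The *reach* $U(F)$ is the set of nodes $v$ such that every node other than $r$ on the $r,v$-path in $D$ is covered by an arc of $F$.

If $uv$ covers $c$, then $u$ is a proper ancestor of $c$. The reach contains $r$ and is closed under taking ancestors.

**Lemma 6.** *Let $H$ be a tree that contains $r$ and satisfies $\deg_H(v)\le b(v)$ for all its nodes. Then $V(H)\subseteq U(F)$ for some admissible set $F$.*

**Proof.** Direct $H$ away from $r$, and let $F$ consist of those of its arcs that belong to $A$. Every node of $H$ other than $r$ has an entering arc, so $F$ is admissible.

Let $v\in V(H)$, and let $c\ne r$ lie on the $r,v$-path in $D$. The $r,v$-path in $H$ starts outside $N_c$ and ends inside it. It therefore has an arc $uz$ with $u\notin N_c$ and $z\in N_c$. The node $u$ is not a descendant of $z$, so it is an ancestor of $z$. Hence $uz\in F$, and this arc covers $c$. ∎

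### 3.2 Weighted witness sets

Let $T\ge2$ be an integer *target*. A *$T$-tree* is a tree rooted at $r$, of height at most $T$, in which each node has at most $T$ children.

Let $\mathcal P_v$ be the set of $r,v$-paths in $G$ with at most $T$ edges, directed from $r$ to $v$. The system $\mathrm{LP}(T)$ has nonnegative variables $y_v$ for nodes, $x_{uz}$ for ordered pairs of adjacent nodes, and $f_P$ for paths:

$$
\begin{aligned}
&y_r=1,\qquad y(R)\ge k,\qquad y_v\le1 &&\text{for all } v,\\
&\textstyle\sum_{P\in\mathcal P_v}f_P=y_v &&\text{for all } v\ne r,\\
&\textstyle\sum_{P\in\mathcal P_v:\,uz\in P}f_P\le x_{uz} &&\text{for all } v\ne r \text{ and all } uz,\\
&\textstyle\sum_z x_{uz}\le T\,y_u &&\text{for all } u.
\end{aligned}
$$

**Lemma 7.** *If some $T$-tree contains at least $k$ terminals, then $\mathrm{LP}(T)$ is feasible. In time polynomial in $n$ and $T$, one can find a solution or decide that there is none.*

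**Proof.** Given such a tree, set the variables of its nodes, its arcs and its paths from $r$ to one. Set all other variables to zero. This is a solution.

For the second claim, form a layered digraph with nodes $(u,i)$ for $0\le i\le T$, and with an arc from $(u,i)$ to $(z,i+1)$ whenever $u$ and $z$ are adjacent. Replace the path variables of $v$ by a flow of value $y_v$ from $(r,0)$ to the copies of $v$. Require this flow to put at most $x_{uz}$ in total on the copies of $uz$.

The new system has polynomial size, and every solution of $\mathrm{LP}(T)$ gives a solution of it. Conversely, each flow decomposes into walks in $G$ with at most $T$ edges. Erasing their cycles gives the required paths. ∎

The next lemma turns a fractional form of (1) into an integral assignment. The assignment may omit many nodes. It makes up for them by valuing each assigned node at the larger of two $y$-values.

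**Lemma 8.** *Let $(x,y,f)$ satisfy $\mathrm{LP}(T)$, and let $r\in W\subseteq N$. Let $Q\subseteq N\setminus W$ be a set of nodes whose pairwise distances in $G-W$ exceed $2T$, with weights $\omega:Q\to\mathbb Z_{\ge0}$. For $q\in Q$, let $X_q$ be the set of nodes within distance $T$ of $q$ in $G-W$. In polynomial time one can find $Q'\subseteq Q$ and $g:Q'\to W$ such that:*

1. *$g(q)$ has a neighbour in $X_q$, for each $q\in Q'$;*
2. *$|g^{-1}(u)|\le T$, for each $u\in W$;*
3. *$\sum_{q\in Q'}\omega(q)\max\{y_q,y_{g(q)}\}\ \ge\ \sum_{q\in Q}\omega(q)\,y_q$.*

**Proof.** For $q\in Q$ and $u\in W$, let $h_{qu}$ be the total $f$-value of the paths in $\mathcal P_q$ whose last node in $W$ is $u$. Every path in $\mathcal P_q$ has a last node in $W$, since $r\in W$. The node following it lies in $X_q$. Hence $h_{qu}\le\sum_{z\in X_q}x_{uz}$. The sets $X_q$ are pairwise disjoint, so

$$\sum_{u\in W}h_{qu}=y_q\quad(q\in Q),\qquad \sum_{q\in Q}h_{qu}\le T\,y_u\quad(u\in W). \tag{2}$$

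Form a bipartite graph on $Q\cup W$ in which $q$ is joined to $u$ if $u$ has a neighbour in $X_q$. Give this edge the profit $\omega(q)\max\{y_q,y_u\}$. Give capacity one to each node of $Q$, and capacity $T$ to each node of $W$.

Put $\xi_{qu}=h_{qu}/\max\{y_q,y_u\}$ if $h_{qu}>0$, and $\xi_{qu}=0$ otherwise. By (2), we have $\sum_u\xi_{qu}\le1$ and $\sum_q\xi_{qu}\le T$. Thus $\xi$ is a fractional assignment that respects the capacities. Its profit is

$$\sum_{q,u}\omega(q)h_{qu}=\sum_q\omega(q)y_q.$$

The capacitated bipartite matching polytope is integral [15]. An integral assignment of maximum profit therefore gives $Q'$ and $g$. ∎

## 4 Additive 1-approximation algorithm for k-trees

We use the notation of Section 3.1. By Lemma 6, some admissible set has a reach of weight at least $\mathrm{OPT}$. We first show how to turn a reach into a tree, and then how to find the heaviest reach.

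### 4.1 From admissible sets to trees

The following construction resembles the chain decomposition of a depth-first search tree [14].

**Lemma 9.** *Given an admissible set $F$, one can find in polynomial time a tree $H$ in $G$ with $U(F)\subseteq V(H)$ and $\deg_H(v)\le b(v)+1$ for all its nodes.*

**Proof.** We grow $H$ from the single node $r$, keeping $V(H)$ closed under taking ancestors in $D$.

Suppose that $U(F)\not\subseteq V(H)$. Since $U(F)$ is closed under taking ancestors, there is a node $c\in U(F)\setminus V(H)$ with $p(c)\in V(H)$. No node of $N_c$ is in $H$. Choose an arc $uv\in F$ that covers $c$. Its tail $u$ is a proper ancestor of $c$, so $u\in V(H)$.

Add to $H$ the edge $uv$ and the $c,v$-path of $D$. This attaches a path of new nodes to $H$ by one edge at its end $v$. Hence $H$ remains a tree, and its node set remains closed under taking ancestors. Repeat until $U(F)\subseteq V(H)$.

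A node has degree at most two when it joins $H$. Afterwards it gains an edge only when it is the tail of the chosen arc, and no arc is chosen twice. So $\deg_H(r)\le\beta(r)=b(r)$, and every other node $v$ has degree at most $2+\beta(v)=b(v)+1$. ∎

### 4.2 Contraction of a subtree

A covered node contributes to the reach only if all its non-root ancestors are covered too. To remove this dependence, we summarize each subtree by one number, which serves as the penalty for leaving its root uncovered.

For $c\in N$, let $A_c$ be the set of arcs of $A$ with tail in $N_c$. These arcs also have their heads in $N_c$, and they cover only nodes of $N_c\setminus\{c\}$. For $F\subseteq A_c$, let $U_c(F)$ be the set of nodes $v\in N_c$ such that every node other than $c$ on the $c,v$-path in $D$ is covered by $F$. Define

$$
\begin{aligned}
\mathrm{val}(c)&=\max\{w(U_c(F)) : F\subseteq A_c \text{ admissible}\},\\
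\mathrm{pen}_c(F)&=\sum_{d\in N_c\setminus\{c\}\text{ not covered by }F}\mathrm{val}(d).
\end{aligned}
$$

The same capacities $\beta$ are used for every $c$. Note that $A_r=A$ and $U_r(F)=U(F)$.

**Lemma 10.** *For each node $c$, the minimum of $\mathrm{pen}_c(F)$ over admissible sets $F\subseteq A_c$ equals $w(N_c)-\mathrm{val}(c)$. Every minimizer $F$ satisfies $w(U_c(F))=\mathrm{val}(c)$.*

**Proof.** We use induction on $|N_c|$. If $c$ is a leaf, then the penalty is zero and $\mathrm{val}(c)=w(c)$, so both claims hold.

Otherwise, let $F\subseteq A_c$ be admissible. Let $d_1,\dots,d_\ell$ be the uncovered nodes of $N_c\setminus\{c\}$ that have no uncovered proper ancestor in $N_c\setminus\{c\}$. Then the sets $U_c(F),N_{d_1},\dots,N_{d_\ell}$ partition $N_c$.

Put $F_i=F\cap A_{d_i}$. No arc of $F$ enters $N_{d_i}$, so a node of $N_{d_i}$ is covered by $F$ if and only if it is covered by $F_i$. Therefore

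$$
\begin{aligned}
\mathrm{pen}_c(F)&=\sum_{i=1}^\ell\big(\mathrm{val}(d_i)+\mathrm{pen}_{d_i}(F_i)\big)\\
&\ge\sum_{i=1}^\ell w(N_{d_i})\\
&=w(N_c)-w(U_c(F))\\
&\ge w(N_c)-\mathrm{val}(c),
\end{aligned}\tag{3}
$$

where the first inequality is the induction hypothesis.

We now show that equality can be attained. Start with an admissible $F$ for which $w(U_c(F))=\mathrm{val}(c)$, and replace each $F_i$ by an admissible minimizer of $\mathrm{pen}_{d_i}$. The new set is admissible, because $F_i$ contained all arcs of $F$ with tail in $N_{d_i}$.

The replacement affects the coverage of nodes only inside the sets $N_{d_i}\setminus\{d_i\}$. It therefore changes neither $U_c(F)$ nor the nodes $d_i$. Both inequalities in (3) are now tight, which proves the first claim.

It follows that every minimizer makes the last inequality in (3) tight. This is the second claim. ∎

### 4.3 Algorithm

Covering a rooted tree by ancestor–descendant paths is a classical flow problem, since its constraint matrix is a network matrix [15]. Our degree bounds apply only to tails, so they fit into the same network.

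**Lemma 11.** *Given $\mathrm{val}(d)$ for all $d\in N_c\setminus\{c\}$, an admissible minimizer of $\mathrm{pen}_c$ can be found by one minimum-cost circulation computation.*

**Proof.** Build a network with two nodes $u,u'$ for each $u\in N_c$, and with the following arcs.

| Arc | For each | Capacity | Cost |
|---|---|---|---|
| $u\to u'$ | $u\in N_c$ | $\beta(u)$ | $0$ |
| $u'\to v$ | $uv\in A_c$ | $\infty$ | $0$ |
| $d\to p(d)$, first copy | $d\in N_c\setminus\{c\}$ | $1$ | $-\mathrm{val}(d)$ |
| $d\to p(d)$, second copy | $d\in N_c\setminus\{c\}$ | $\infty$ | $0$ |

Every directed cycle uses an arc of the first kind, so the minimum cost is finite. An integral optimal circulation can be found in polynomial time [15]. For $F\subseteq A_c$, let $\mathrm{gain}(F)$ be the sum of $\mathrm{val}(d)$ over the nodes $d$ covered by $F$. Minimizing the penalty is the same as maximizing the gain.

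Let $F$ be admissible. For each $uv\in F$, send one unit along $u\to u'\to v$ and then up the tree to $u$. At least one unit passes from each covered node $d$ to $p(d)$. Route one such unit on the first copy and the rest on the second. This circulation has cost $-\mathrm{gain}(F)$.

Conversely, take an integral circulation, and let $F$ consist of the arcs $uv$ for which $u'\to v$ carries flow. Then $F$ is admissible. For $d\ne c$, consider the node set $\{u,u':u\in N_d\}$. The only arcs leaving it are the two copies of $d\to p(d)$. The arcs entering it are the arcs $u'\to v$ for which $uv$ covers $d$. So flow passes from $d$ to $p(d)$ only if $F$ covers $d$. Since $\mathrm{val}(d)\ge0$, the cost is at least $-\mathrm{gain}(F)$.

Hence an optimal integral circulation gives an admissible set of maximum gain. ∎

> **Algorithm 1:** `heavy-tree`$(G,r,w,b)$
>
> 1. Compute a depth-first search tree $D$ rooted at $r$.
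> 2. For each node $c$, taking descendants before ancestors:
>    - find a minimizer $F_c$ of $\mathrm{pen}_c$ using Lemma 11;
>    - set $\mathrm{val}(c)=w(N_c)-\mathrm{pen}_c(F_c)$.
> 3. Return the tree that Lemma 9 builds from $F_r$.

**Proof of Theorem 2.** By Lemma 10, Algorithm 1 computes each value correctly, and $w(U(F_r))=\mathrm{val}(r)$. By Lemma 6 and the nonnegativity of $w$, we have $\mathrm{val}(r)\ge\mathrm{OPT}$. By Lemma 9, the returned tree contains $U(F_r)$ and exceeds no degree bound by more than one. ∎

**Theorem 1 (restated).** *There is a polynomial-time algorithm that finds a tree with at least $k$ terminals and maximum degree at most $\Delta^*+1$.*

**Proof.** Let $w$ be the indicator function of $R$. Run Algorithm 1 for every root $r$ and every uniform bound $b\in\{1,\dots,n-1\}$. Among the returned trees with at least $k$ terminals, output one of smallest maximum degree. By Theorem 2, a run with $b=\Delta^*$ and with $r$ in an optimal tree returns such a tree of maximum degree at most $\Delta^*+1$. ∎

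Although the algorithm does not need it, the same network shows that admissible sets capture exactly the witness sets of $D$. This parallels the exactness result for single-source instances in [18].

**Proposition 12.** *Let $U\ni r$ be closed under taking ancestors. The following are equivalent.*

1. *There is no admissible set $F$ with $U\subseteq U(F)$.*
2. *There are nodes $c_1,\dots,c_\ell\in U\setminus\{r\}$ such that the sets $N_{c_i}$ are pairwise disjoint and $\ell>\beta(W)$, where $W$ is the set of tails of the arcs of $A$ that enter these sets.*

**Proof.** No arc covers two of the nodes $c_i$, so the second statement implies the first.

Now assume the first statement. Take the network for $c=r$, delete the first copies, and put a lower bound of one on $d\to p(d)$ for each $d\in U\setminus\{r\}$. This network has no feasible integral circulation. By Hoffman's circulation theorem [15], there is a node set $Z$ for which the total lower bound on the leaving arcs exceeds the total capacity of the entering arcs.

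No arc of infinite capacity enters $Z$, so $Z\cap N$ is closed under taking descendants. Let $c_1,\dots,c_\ell$ be the nodes of $(U\cap Z)\setminus\{r\}$ whose parents are outside $Z$. Their subtrees are disjoint, and the total lower bound leaving $Z$ is $\ell$. If $uv$ covers some $c_i$, then $u'\in Z$ and $u\notin Z$. So the capacity entering $Z$ is at least $\beta(W)$, and $\ell>\beta(W)$. ∎

## 5 Telephone k-multicast

Fix a target $T\ge2$ and a solution $(x,y,f)$ of $\mathrm{LP}(T)$. We work with weights $w:N\to\mathbb Z_{\ge0}$, starting from the indicator function of $R$. A node is *active* if it has positive weight and is not the root. The *LP value* of $w$ is

$$\Phi(w)=\sum_{v\in N}w(v)\,y_v.$$

We repeatedly gather the weight onto heavier nodes without decreasing $\Phi$. Each such step can be undone by $O(T)$ rounds of calls.

### 5.1 Contraction of the weights for target T

> **Algorithm 2:** `contract`$(w)$
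>
> 1. **Cores.** Declare $\{r\}$ a core and set $W=\{r\}$. While some node $z$ of $G-W$ has at least $T$ active nodes within distance $2T$ in $G-W$, choose exactly $T$ of them. Take the union of the paths to them in a breadth-first search tree of $G-W$ from $z$. Declare this tree a core, and add its nodes to $W$.
> 2. **Leaders.** Set $Q=\emptyset$, and scan the active nodes $a\notin W$ in nonincreasing order of $y_a$. If some $q\in Q$ is within distance $2T$ of $a$ in $G-W$, make one such $q$ the leader of $a$. Otherwise, add $a$ to $Q$ and make it its own leader. Let $\omega(q)$ be the total weight of the nodes led by $q$.
> 3. **Assignment.** Apply Lemma 8 to $W$, $Q$ and $\omega$, obtaining $Q'$ and $g$.
> 4. **Hubs.** For each core $K$, let its hub be a node of largest $y$-value in $V(K)\cup g^{-1}(V(K))$. For the core $\{r\}$, choose $r$.
> 5. **New weights.** Move to the hub of $K$ the weights of the nodes of $K$, and the weights of the nodes whose leaders lie in $g^{-1}(V(K))$. Discard all other weights. Return the resulting function $w'$.

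The cores are node-disjoint, and different cores have different hubs. The choice of $r$ in Step 4 is valid because $y_r=1$.

**Lemma 13.** *We have $\Phi(w')\ge\Phi(w)$. If every active node of $w$ has weight at least $\mu$, then every active node of $w'$ has weight at least $T\mu$.*

**Proof.** The weight of a node $v\in W$ moves to a node whose $y$-value is at least $y_v$. For $q\in Q'$, the weight $\omega(q)$ moves to a node whose $y$-value is at least $\max\{y_q,y_{g(q)}\}$. By Lemma 8,

$$\Phi(w')\ge\sum_{v\in W}w(v)y_v+\sum_{q\in Q}\omega(q)y_q.$$

The scanning order ensures that $y_q\ge y_a$ whenever $q$ leads $a$. So the last sum is at least $\sum_{a\notin W}w(a)y_a$, which proves the first claim.

An active node of $w'$ is the hub of a core other than $\{r\}$. This core contains at least $T$ active nodes of $w$, which proves the second claim. ∎

To undo a contraction, we use an elementary bound. Here a leaf is a node without children.

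**Lemma 14.** *The root of a tree with height at most $h$ and at most $\lambda$ leaves can inform the whole tree in $h+\lambda-1$ rounds.*

**Proof.** Once informed, each node $u$ calls its $d(u)$ children in consecutive rounds. A node is then informed by round $\sum_u d(u)$, where the sum is over its proper ancestors. There are at most $h$ such ancestors, and the sum of $d(u)-1$ over all non-leaf nodes is at most $\lambda-1$. ∎

**Lemma 15.** *Let $w'$ be the output of Algorithm 2 on $w$, and let $I$ be a set of informed nodes. In polynomial time one can find a schedule of at most $11T$ rounds after which the informed set $I'$ satisfies $w(I')\ge w'(I)$.*

**Proof.** Call a core *live* if its hub is in $I$. Call $q\in Q'$ *live* if $g(q)$ lies in a live core. It suffices to inform all nodes of live cores and all nodes with live leaders, since their total $w$-weight is $w'(I)$.

For $q\in Q'$, let $P_q$ be a shortest path in $G-W$ from $q$ to a neighbour of $g(q)$ in $X_q$, extended by the edge to $g(q)$. It has at most $T+1$ edges, and all its nodes except $g(q)$ lie in $X_q$. Recall that the sets $X_q$ are pairwise disjoint and avoid $W$.

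The schedule has four stages. In each stage we apply Lemma 14 in parallel to node-disjoint trees whose roots are informed. Calls to nodes that are already informed are omitted.

1. Each hub $q\in I\setminus W$ informs $g(q)$ along $P_q$. These paths end in different cores, so they are disjoint. This takes at most $T+1$ rounds. Every live core now contains an informed node.

2. Root each live core at an informed node, and inform the whole core. A core has diameter at most $4T$ and at most $T+1$ nodes of degree one. This takes at most $5T$ rounds.

3. Each node $u$ of a live core informs the nodes $q\in g^{-1}(u)$ along the paths $P_q$. For each $u$, these paths form a tree of height at most $T+1$ with at most $T$ leaves. The trees of different nodes $u$ are disjoint. This takes at most $2T$ rounds, and all live leaders are now informed.

4. Grow a breadth-first search forest in $G-W$ from all live leaders at once. Keep only its paths to the active nodes that have live leaders. Each remaining tree has height at most $2T$. Its leaves are active nodes within distance $2T$ of its root in $G-W$. By the stopping rule in Step 1 of Algorithm 2, there are at most $T-1$ of them. Informing these trees takes at most $3T-2$ rounds.

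The total is at most $11T-1$ rounds. ∎

### 5.2 Algorithm

> **Algorithm 3:** `multicast`$(G,r,R,k,T)$
>
> 1. Delete all nodes at distance more than $T$ from $r$.
> 2. Solve $\mathrm{LP}(T)$. If it is infeasible, return $\emptyset$.
> 3. Let $w_0$ be the indicator function of the remaining terminals, and let $J=\lceil\log k/\log T\rceil$. For $j=1,\dots,J$, let $w_j$ be the output of Algorithm 2 on $w_{j-1}$.
> 4. If $w_J$ has an active node, inform one such node along a shortest path from $r$.
> 5. For $j=J,\dots,1$, extend the schedule by Lemma 15, applied to $w_{j-1}$, $w_j$ and the current informed set. Return the schedule.

All contractions in Step 3 use the same LP solution.

**Proposition 16.** *Algorithm 3 either returns $\emptyset$, in which case no $T$-tree contains $k$ terminals, or it informs at least $k$ terminals in at most $12\,T\lceil\log k/\log T\rceil$ rounds.*

**Proof.** Step 1 deletes no node of any $T$-tree, and it preserves the distances from $r$ to the remaining nodes. The first case therefore follows from Lemma 7.

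Otherwise, $\Phi(w_0)\ge k$. By Lemma 13, we have $\Phi(w_J)\ge k$, and every active node of $w_J$ has weight at least $T^J\ge k$. If there is an active node, then Step 4 informs one within $T$ rounds. If there is none, then $w_J(r)=\Phi(w_J)\ge k$. In both cases, the informed set has $w_J$-weight at least $k$ after Step 4.

By Lemma 15, the informed set has $w_{j-1}$-weight at least $k$ after iteration $j$ of Step 5. At the end it therefore contains at least $k$ terminals. The number of rounds is at most $T+11TJ\le12TJ$. ∎

**Theorem 3 (restated).** *Telephone $k$-multicast and min-poise $k$-tree have deterministic polynomial-time $O(\log k/\log\log k)$-approximation algorithms. The multicast schedule has at most $12\,\tau^*\lceil \log k/\log\tau^*\rceil$ rounds.*

**Proof.** Run Algorithm 3 for $T=2,\dots,2n$, and keep the shortest schedule.

Every schedule defines a *call tree*, in which the parent of a node is the node that first called it. The call tree of a schedule with $\tau$ rounds is a $\tau$-tree. Since $k\ge3$, we have $2\le\tau^*<n$. Proposition 16 with $T=\tau^*$ gives the stated number of rounds.

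Let $\pi^*$ be the optimal poise, so that $2\le\pi^*\le2n$. An optimal tree is a $\pi^*$-tree. By Proposition 16 with $T=\pi^*$, the call tree of our schedule has poise at most $24\,\pi^*\lceil\log k/\log\pi^*\rceil$.

It remains to bound $\lceil\log k/\log T\rceil$ for $T\in\{\tau^*,\pi^*\}$. If $T\ge\sqrt{\log k}$, then this is at most $\lceil2\log k/\log\log k\rceil$. Otherwise, we use the fact that a $T$-tree has at most $T^{T+1}$ nodes. This gives $k\le T^{T+1}$, so

$$\lceil\log k/\log T\rceil\le T+1<\sqrt{\log k}+1.$$

Both bounds are $O(\log k/\log\log k)$. ∎

## 6 Conclusion

For the three problems studied here, having to choose the $k$ terminals does not weaken the classical guarantees for a prescribed terminal set. The minimum degree can be approximated to within one, which is optimal unless P = NP. Multicast time and poise can be approximated to within a factor $O(\log k/\log\log k)$.

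Our results do not decide whether telephone $k$-multicast has a constant-factor approximation. They also do not cover edge costs. It would be interesting to find a tree on $k$ terminals whose cost is within a constant factor of the best degree-bounded tree, and whose degrees exceed the bounds by an additive constant.
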